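\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\operatorname{RR}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\bB}{\mathbb B}
\newcommand{\bK}{\mathbb K}
\newcommand{\bM}{\mathbb M}
\newcommand{\wA}{\widetilde A}
\newcommand{\ep}{\epsilon}
\newcommand{\tmin}{\otimes_{\min}}
\newcommand{\tmax}{\otimes_{\max}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }

\title{\bf On the Real Rank of Pure $C^*$--algebras\\ and of Tensor Products with $B(\cH)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a $C^*$--algebra has real rank at most one in two cases: when it is pure, and when it is a tensor product, for any $C^*$--norm, of a properly infinite von Neumann algebra with an arbitrary $C^*$--algebra. The first case includes all purely infinite $C^*$--algebras. Neither case requires simplicity, separability, or exactness. It follows that $B(\cH)\otimes B(\cH)$, whose real rank Osaka showed in 1999 to be non--zero, has real rank exactly one. We also answer a question of H.~Thiel by showing that the maximal tensor square of the Calkin algebra has real rank one.
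\end{abstract}

\section{Introduction.}

Brown and Pedersen [BP1] introduced the real rank, $\RR(A)$, as a non--commutative version of covering dimension. Unlike dimension, it is not subadditive for products: Kodaka and Osaka [KO] found two algebras of real rank zero whose tensor product does not have real rank zero. Let $\bB$ be the algebra of bounded operators on a separable infinite dimensional Hilbert space, $\bK$ the ideal of compact operators, and $Q=\bB/\bK$. Osaka [O, Corollary 1.2] proved that $\RR(\bB\tmin\bB)\neq0$. The value of this rank has remained undetermined, and I am not aware of any earlier finite upper bound. Thiel, using his results on extensions [T1], showed in [T2, Example 4.12] that
\[
\RR(\bB\tmax\bB)=\RR(\bB\tmax Q)=\max(1,\RR(Q\tmax Q)).
\]
He asked for the value of $\RR(Q\tmax Q)$, [T2, Question 4.13], and suspected that it is not zero, although $\RR(Q\tmin Q)=0$. We will see that all the ranks in question equal one.

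The same method applies to a large abstract class, the pure $C^*$--algebras of Winter [Wi], cf.\ also [APTV]. These are defined by comparison and divisibility in the Cuntz semigroup. They include the $\mathcal Z$--stable algebras and the purely infinite algebras, but in general they come with no tensor factorization and no supply of central sequences. For simple algebras the real rank is bounded by way of a dichotomy. A purely infinite simple algebra has real rank zero, by Zhang [Z]. A separable simple pure algebra which is stably finite has stable rank one, and hence real rank at most one, by Lin [L], who extended a theorem of R{\o}rdam [R2]. No such dichotomy holds for non--simple algebras. Pasnicu and R{\o}rdam [PR] determined which separable purely infinite algebras have real rank zero, but their theorem gives no bound for the others. We will see that every pure $C^*$--algebra has real rank zero or one.

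The starting point is Brown's proof of [Br, Theorem 3.12 and Corollary 3.15]. It rests on the observation, [Br, Lemma 2.6], that a column of two or more self--adjoint operators is never surjective. Brown maps the part of the space on which the column fails to be bounded below into the complement of its range. To preserve self--adjointness he must add the adjoints of the entries of this map, and he makes those terms harmless by keeping the target almost orthogonal to the source. The room needed for this comes from a stable ideal. Lemmas 3.1 and 3.7 below are versions of his perturbation. Stability is replaced by the invertibility of $a\pm i\lambda$ for self--adjoint $a$, which parametrizes an approximate complement of the range explicitly. We also borrow the practice of treating a closed subset of the primitive ideal space by a perturbation too small to undo what was gained elsewhere. This underlies the countable sum theorem, [BP2, Theorem 2.12], used throughout [Br].

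The two upper bounds mentioned in the abstract are Corollary 3.5 and Theorem 3.9. The former comes from Theorem 3.4, on algebras with Kirchberg's squeezing property, and the lemmas for that theorem are also needed for the latter. Corollary 3.10 completes the calculation of real rank for separable purely infinite algebras. Section 4 contains the lower bound needed for Thiel's question.

\section{Preliminaries.}

\head{2.1. Definitions.}
Ideals are closed and two--sided unless called left ideals. We write $\wA$ for $A$ if $A$ is unital and for its unitization otherwise. A tuple $(x_1,\dots,x_n)$ in a unital $C^*$--algebra is \textit{unimodular} if it generates the algebra as a left ideal, or equivalently if $\sum x_i^*x_i$ is invertible. This is an open condition. It fails if and only if, in some representation, all the $x_i$ annihilate a common unit vector. The inequality $\RR(A)\leq1$ means that the unimodular pairs are dense in $(\wA_{\rm sa})^2$. Real rank does not increase on passing to quotients or, by [H, Theorem 1.4], to ideals.

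For $\delta>0$ let $g_\delta(t)=\max(0,1-|t|/\delta)$, and for self--adjoint $a,b$ let
\[
T_\delta(a,b)=g_\delta(a)+b\,g_\delta(a)\,b .
\]
This element is continuous in $a$ and decreases when $\delta$ decreases.

An element or subalgebra is \textit{full} if it lies in no proper ideal. Let $T$ be a positive element of a unital algebra $A$, and let $\beta>0$. Two remarks will be used repeatedly. First, $(\beta-T)_+$ is full if and only if no irreducible representation $\pi$ satisfies $\pi(T)\geq\beta$. Second, $u^*Tu\leq\beta u^*u$ for every $u$ in $\overline{(\beta-T)_+A}$.

\head{2.2. Cuntz Comparison.}
For positive $c,d$ in $A\otimes\bK$, write $[c]\leq[d]$ if $c$ is a limit of elements $z^*dz$. The resulting classes form the ordered semigroup $\Cu(A)$ under orthogonal sum. We have $[x^*x]=[xx^*]$ and $[c+d]\leq[c]+[d]$, and $[c]\leq[d]$ whenever $c$ is in the hereditary subalgebra generated by $d$. The following are standard consequences of [R1, Proposition 2.4].

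(i) If $[c]\leq[d]$ and $\ep>0$, then $(c-\ep)_+=z^*dz$ for some $z$, and $[(c-\ep)_+]\leq[(d-\kappa)_+]$ for some $\kappa>0$.

(ii) Suppose $c\in\bM_m(A)_+$, $d\in\bM_n(A)_+$, and $[c]\leq[d]$. If $f:[0,\infty)\to[0,1]$ is continuous and vanishes near $0$, then $f(c)=u^*u$ for some $u$ in $\overline{d\,\bM_{n,m}(A)}$.

In particular, if $A$ is unital, $d\in A_+$, and $[1]\leq[d]$, then $\overline{dA}$ contains an isometry. A unital algebra is \textit{properly infinite} if $2[1]\leq[1]$, that is, if it contains two isometries with orthogonal ranges.

\head{2.3. Pure $C^*$--algebras.}
The algebra $A$ is \textit{pure} if the following two conditions hold.

(i) (Almost unperforation.) If $x,y\in\Cu(A)$ and $(k+1)x\leq ky$ for some $k\geq1$, then $x\leq y$.

(ii) (Almost divisibility.) If $c\in(A\otimes\bK)_+$, $\ep>0$, and $n\geq1$, then there is a positive $d$ with $n[d]\leq[c]$ and $[(c-\ep)_+]\leq(n+1)[d]$.

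If $c$ is in $A$, then $d$ may be taken in $A$. To see this, apply (ii) with $\ep/2$, and use 2.2(i) to replace $d$ by some $(d-\kappa)_+=z^*cz$, which has the same class as $c^{1/2}zz^*c^{1/2}\in A$. Quotients of pure algebras are pure, cf.\ [PTV]. If $A$ is purely infinite in the sense of Kirchberg and R{\o}rdam [KR], then $2x=x$ for all $x$ in $\Cu(A)$, so $A$ is pure.

\head{2.4. The Squeezing Property.}
A unital $C^*$--algebra $A$ has the \textit{squeezing property} if for every $x$ in $A$ and $\ep>0$ there are isometries $s,t$ in $A$ with $\|s^*xt\|<\ep$. The concept is due to Kirchberg [K], who used it in connection with $K_1$--injectivity.

The property clearly passes to quotients. Also, one pair of isometries can be made to serve for any finite set. Indeed, if $s,t$ serve for $x_1,\dots,x_{n-1}$ and $s',t'$ serve for $s^*x_nt$, then $ss',tt'$ serve for $x_1,\dots,x_n$. By approximating with finite sums of elementary tensors, and using $s\otimes1$ and $t\otimes1$, we see that the property passes from $A$ to $A\tmax D$ for every unital $D$.

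No novelty is claimed for the first of the next two lemmas. The second will be used in the proof of 3.7.

\head{Lemma 2.5.}\textit{Every properly infinite von Neumann algebra has the squeezing property.}

\begin{proof}
Apply the comparison theorem to the kernel projections of $x$ and $x^*$. After splitting by a central projection, and replacing $x$ by $x^*$ on one summand, we may assume $x=v|x|$ for an isometry $v$. Let $s_1,s_2$ be isometries with orthogonal ranges. Put $s=vs_1$, and let $t$ be the isometry in the polar decomposition of the left invertible element $(|x|+\ep)^{-1}s_2$. Then $s^*v(|x|+\ep)t=0$, so $\|s^*xt\|\leq\ep$.
\end{proof}

\head{Lemma 2.6.}\textit{Let $y,c\in\bM_n(A)_+$ and $\lambda>0$. There is a positive $w$ in $y\,\bM_n(A)\,y$ such that $[y]\leq[w]+[c]$ and $\|cu\|\leq\lambda\|u\|$ for every column $u$ in $\overline{wA^n}$.}

\begin{proof}
Let $q=y(\lambda^2-c^2)y$ and $w=yq_+y$. If $u=yq_+u'$, then $u^*(\lambda^2-c^2)u=u'^*q_+^3u'\geq0$. This gives the norm estimate. Since $\lambda^2y^2\leq q_++yc^2y$, we have $[y]\leq[q_+]+[c]$. Since $\lambda^2y^2\geq q$, we have $\lambda^2q_+^{1/2}y^2q_+^{1/2}\geq q_+^2$, and hence $[w]=[q_+^{1/2}y^2q_+^{1/2}]\geq[q_+]$.
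\end{proof}

\section{Main Results.}

Both theorems of this section end with the same perturbation. Informally, it requires a copy of the kernel of $a$ which is almost orthogonal both to that kernel and to its image under $b$.

\head{Lemma 3.1.}\textit{Let $a,b$ be self--adjoint elements of a unital $C^*$--algebra, and let $0<\gamma<1/2$ and $\delta>0$. Suppose $u$ is a contraction such that $\|u^*T_\delta(a,b)u\|\leq\gamma^2$ and $u^*u=f(a)$, where $f$ is continuous and $f(0)=1$. Then $(a,\,b+2\gamma(u+u^*))$ is unimodular.}

\begin{proof}
If not, both entries annihilate a unit vector $\xi$ in some representation. Let $e=g_\delta(a)^{1/2}$. Then $e\xi=\xi$ and $\|u\xi\|=1$. By hypothesis $\|eu\|\leq\gamma$ and $\|ebu\|\leq\gamma$, so $\|u^*\xi\|\leq\gamma$ and $|\langle b\xi,u\xi\rangle|\leq\gamma$. Therefore
\[
0=|\langle b\xi+2\gamma u\xi+2\gamma u^*\xi,\;u\xi\rangle|\geq2\gamma-\gamma-2\gamma^2>0,
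\]
a contradiction.
\end{proof}

\head{Lemma 3.2.}\textit{Assume $A$ has the squeezing property. Let $a\in A_{\rm sa}$, let $y\in A$ be left invertible, and let $\ep,\eta>0$. Then there are $a'$ in $A_{\rm sa}$ and an isometry $v$ in $A$ such that $\|a'-a\|\leq\ep$ and $\dist(yv,a'A)<\eta$.}

\begin{proof}
Put $R_\pm=(a\mp i\ep)^{-1}$, and regard $A$ as a subalgebra of $A_\infty=\ell^\infty(A)/c_0(A)$. By 2.4 there are isometries $s_+,s_-$ in $A_\infty$ with
\[
s_+^*s_-=0\quad\text{and}\quad s_+^*\,y^*R_+^*R_-y\,s_-=0 .
\]
The elements $R_\pm ys_\pm$ are left invertible. Define
\[
z_\pm=s_\pm|R_\pm ys_\pm|^{-1},\qquad \zeta_\pm=R_\pm yz_\pm .
\]
Then $\zeta_+$ and $\zeta_-$ are isometries with orthogonal ranges. Since $z_+^*z_-=0$, the element $z=z_++z_-$ is left invertible. Let
\[
k=i\ep(\zeta_-\zeta_+^*-\zeta_+\zeta_-^*),
\]
a self--adjoint element of norm $\ep$. We have $a\zeta_\pm=yz_\pm\pm i\ep\zeta_\pm$ and $k(\zeta_++\zeta_-)=i\ep(\zeta_--\zeta_+)$. Hence
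\[
(a+k)(\zeta_++\zeta_-)=yz .
\]
Thus $(a+k)w=yv$, where $v=z|z|^{-1}$ is an isometry and $w=(\zeta_++\zeta_-)|z|^{-1}$. Represent $k$ by self--adjoint elements $k_n$ of norm at most $\ep$, $v$ by isometries $v_n$, and $w$ by elements $w_n$. For large $n$, $a+k_n$ and $v_n$ have the required properties.
\end{proof}

\head{Lemma 3.3.}\textit{Assume $A$ has the squeezing property. Let $a,b\in A_{\rm sa}$ and $\ep,\beta>0$. Then there are $a'$ in $A_{\rm sa}$ and an isometry $v$ such that $\|a'-a\|\leq\ep$ and $\|v^*T_\delta(a',b)v\|<\beta$ for all sufficiently small $\delta$.}

\begin{proof}
Choose $\eta>0$ with $5\eta^2<\beta$. Lemma 3.2, with $y=1$, gives $a_1$ within $\ep/2$ of $a$, an isometry $v_1$, and an element $w_1$ with $\|a_1w_1-v_1\|<\eta$. Apply it again to $a_1$ and $y=(b+i)v_1$. We obtain $a'$, an isometry $v_2$, and $w_2$ with $\|a'w_2-(b+i)v_1v_2\|<\eta$. Here we take $a'$ within $\ep/2$ of $a_1$, and so close to it that still $\|a'w_1-v_1\|<\eta$. If $v=v_1v_2$, then
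\[
\dist(v,a'A)<\eta\quad\text{and}\quad\dist(bv,a'A)<2\eta .
\]
Since $\|g_\delta(a')^{1/2}a'\|\leq\delta$, for small $\delta$ we have $\|g_\delta(a')^{1/2}v\|<\eta$ and $\|g_\delta(a')^{1/2}bv\|<2\eta$. The result follows.
\end{proof}

\head{Theorem 3.4.}\textit{If the unital $C^*$--algebra $A$ has the squeezing property, then $\RR(A)\leq1$.}

\begin{proof}
Given $a,b$ in $A_{\rm sa}$ and $0<\gamma<1/2$, apply 3.3 with $\ep=\gamma$ and $\beta=\gamma^2$. Then apply 3.1 to $(a',b)$ with $u=v$ and $f=1$. Each entry is changed by at most $4\gamma$.
\end{proof}

\head{Corollary 3.5.}\textit{Let $A$ be a properly infinite von Neumann algebra, a non--zero quotient of one, or any other unital $C^*$--algebra with the squeezing property. Then $\RR(A\otimes_\alpha D)\leq1$ for every $C^*$--algebra $D$ and every $C^*$--norm $\alpha$.}

\begin{proof}
The algebra $A\otimes_\alpha D$ is a quotient of $A\tmax D$, which is an ideal of $A\tmax\widetilde D$. Now use 2.4, 2.5, and 3.4.
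\end{proof}

We turn to pure algebras. The next lemma makes 3.3 available in their properly infinite quotients. It also shows that 3.5 applies when $A$ is unital and purely infinite.

\head{Lemma 3.6.}\textit{If $A$ is unital, pure, and properly infinite, then $A$ has the squeezing property.}

\begin{proof}
If $d\in A_+$ is full, then $[1]\leq k[d]$ for some $k$. Since $(k+1)[1]\leq[1]$, almost unperforation gives $[1]\leq[d]$. Thus $\overline{dA}$ contains an isometry for every full positive $d$.

Let $x\in A$ and $\ep>0$. By 2.3(ii) and 2.2(i) there are $d\in A_+$ and $\kappa>0$ with
\[
2[d]\leq[x^*x]\quad\text{and}\quad[(x^*x-\ep^2)_+]\leq3[(d-\kappa)_+].
\]
Choose $f$ as in 2.2(ii) with $f=1$ on $[\kappa,\infty)$. There are $u_1,u_2$ in $\overline{x^*A}$ with $u_i^*u_j=\delta_{ij}f(d)$. Let $y_i=u_iu_i^*$. Then $y_1y_2=0$, and for every irreducible representation $\pi$ we have $\|\pi(y_1)\|=\|\pi(y_2)\|$. This common norm is $1$ if $\|\pi(x)\|>\ep$. In particular $\pi(y_1)$ is never invertible, so $(\frac12-y_1)_+$ is full. Choose an isometry $t$ in $\overline{(\frac12-y_1)_+A}$. Then $t^*(y_1-\frac12)_+=0$.

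Suppose that $\pi(xtt^*x^*)\geq2\ep^2$ for some irreducible $\pi$. Then $\|\pi(x)\|>\ep$, so there is a non--zero vector $\omega$ in the range of $\pi((y_1-\frac12)_+)$. Also $\pi(x)$ is surjective, so $\pi(x^*)$ has closed range. Since $u_1\in\overline{x^*A}$, it follows that $\omega=\pi(x^*)\sigma$ for some $\sigma\neq0$. But then $\pi(t^*x^*)\sigma=0$, contrary to the supposition.

Therefore $(2\ep^2-xtt^*x^*)_+$ is full. Any isometry $s$ in the closed right ideal which it generates satisfies $\|s^*xt\|^2\leq2\ep^2$.
\end{proof}

In a finite algebra the element $u$ of 3.1 cannot be an isometry, and the kernel of $a$ has to be made small first. For this we adjoin to $a$ some auxiliary entries which are small in the Cuntz semigroup, and make the resulting tuple unimodular one piece at a time. The next lemma is a single step.

\head{Lemma 3.7.}\textit{Let $A$ be pure, and let $c,r_1,r_2\in A_+$ satisfy $\|c\|\leq1$, $[c]\leq[r_1]$, and $[c]\leq k[r_2]$ for some $k\geq1$. Let $a\in\wA_{\rm sa}$, let $\underline x$ be a column in $(\overline{r_1A})^3$, and let $\theta,\eta>0$. Then there are $a'\in a+A_{\rm sa}$, $\underline x'\in(\overline{r_1A})^3$, and $z\in\overline{r_2A}$ such that}

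(i) \textit{$\|a'-a\|\leq2\theta$ and $\|\underline x'-\underline x\|\leq\theta$, and}

(ii) \textit{$c$ is at distance less than $\eta$ from the left ideal of $\wA$ generated by $a'$, $z$, and the entries of $\underline x'$.}

\begin{proof}
Choose $\lambda>0$ with $\lambda/\theta+\lambda<\eta/2$. In $\bM_4(\wA)$ let
\[
G=\begin{pmatrix}1&-(a+i\lambda)^{-1}\underline x^*\\0&1_3\end{pmatrix},\qquad
y=G\,\mathrm{diag}(0,r_1,r_1,r_1)\,G^* .
\]
Then $y\in\bM_4(A)$, and $[y]=3[r_1]$ because $G$ is invertible. Every column $(\zeta,\underline\xi)$ in $\overline{yA^4}$ satisfies
\[
\underline\xi\in(\overline{r_1A})^3\quad\text{and}\quad a\zeta+\underline x^*\underline\xi=-i\lambda\zeta. \tag{1}
\]
Let $w$ be given by Lemma 2.6 for $y$, $\mathrm{diag}(c,0,0,0)$, and $\lambda$. Then $3[c]\leq[y]\leq[w]+[c]$. By induction $(2l+1)[c]\leq l[w]+[c]$ for all $l\geq1$. Taking $l=k$, we get
\[
(k+1)[c]\leq(2k+1)[c]\leq k[w]+[c]\leq k([w]+[r_2]).
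\]
Hence $[c]\leq[w]+[r_2]$.

Choose $f$ as in 2.2(ii) with $\|f(c)c-c\|<\eta/2$. There is a column $\underline u=(\zeta,\underline\xi,\xi')$ in $A^5$ such that
\[
(\zeta,\underline\xi)\in\overline{wA^4},\qquad\xi'\in\overline{r_2A},\qquad\underline u^*\underline u=f(c).
\]
In particular $\|\underline u\|\leq1$, (1) holds, and $\|c\zeta\|\leq\lambda$. Put
\[
a'=a+\theta(\zeta c+c\zeta^*),\qquad\underline x'=\underline x+\theta\underline\xi c,\qquad z=\theta\xi'c .
\]
Then (i) holds, and by (1),
\[
\zeta^*a'+\underline\xi^*\underline x'+\xi'^*z=i\lambda\zeta^*+\theta f(c)c+\theta\zeta^*c\,\zeta^* .
\]
After division by $\theta$, the right side is within $\lambda/\theta+\eta/2+\lambda<\eta$ of $c$.
\end{proof}

The next proposition is related to the small oscillation condition used for simple algebras in [L]. If $A$ is unital, the hypothesis of invertibility modulo $A$ is vacuous.

\head{Proposition 3.8.}\textit{Let $A$ be pure, let $B$ be a full hereditary $C^*$--subalgebra of $A$, and let $a\in\wA_{\rm sa}$ be invertible modulo $A$. Given $n\geq1$ and $\ep>0$, there are $a'\in a+A_{\rm sa}$ and $r\in B_+$ such that $\|a'-a\|<\ep$ and, for all sufficiently small $\delta$,}
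\[
g_\delta(a')\in A\quad\textit{and}\quad n[g_\delta(a')]\leq[r].
\]

\begin{proof}
Say that $d\in A_+$ \textit{controls} $a$ if $a$ is invertible modulo the ideal generated by $d$. It is equivalent that $(a,dy_1,\dots,dy_m)$ be unimodular for some $y_1,\dots,y_m$ in $\wA$. So if $d$ controls $a$, then $(d-\kappa)_+$ controls $a$ for small $\kappa$.

We have $1\in\wA a+A$, and the span of $\wA B_+\wA$ is dense in $A$. Thus $a$ is invertible modulo the ideal generated by finitely many elements of $B_+$, and their sum $r$ controls $a$. By 2.3(ii) there is $r_1\in A_+$ which controls $a$ and satisfies $4n[r_1]\leq[r]$. Choose $\kappa>0$ so that $(r_1-\kappa)_+$ controls $a$. Taking absolute values and rescaling, we obtain positive contractions $c_1,\dots,c_m$ in $A$, with $m\geq1$, such that $[c_j]\leq[(r_1-\kappa)_+]$ and $(a,c_1,\dots,c_m)$ is unimodular. Apply 2.3(ii) again to get $r_2\in A_+$ with
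\[
m[r_2]\leq[r_1]\quad\text{and}\quad[(r_1-\kappa)_+]\leq(m+1)[r_2].
\]
Fix $\eta$ with $0<\eta<\ep$ such that $(a,c_1,\dots,c_m)$ remains unimodular whenever each entry is changed by less than $\eta$.

Starting from $a_0=a$ and $\underline x_0=0$, we construct $a_j\in a+A_{\rm sa}$, $\underline x_j\in(\overline{r_1A})^3$, and $z_j\in\overline{r_2A}$, for $1\leq j\leq m$, such that
\[
\|a_j-a\|<\eta\quad\text{and}\quad\dist(c_i,L_j)<\eta\ \text{ for }i\leq j. \tag{2}
\]
Here $L_j$ is the left ideal generated by $a_j$, the entries of $\underline x_j$, and $z_1,\dots,z_j$. With the $z_i$ fixed, condition (2) for $j-1$ persists under small changes of $a_{j-1}$ and $\underline x_{j-1}$. So the $j$th step is accomplished by Lemma 3.7, with $c=c_j$ and $\theta$ small enough.

By the choice of $\eta$, $L_m=\wA$. Let $a'=a_m$, and let $X$ be the column $(\underline x_m,z_1,\dots,z_m)$. Then
\[
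[X^*X]=[XX^*]\leq3[r_1]+m[r_2]\leq4[r_1].
\]
For small $\delta$ we have $a'^2+X^*X\geq2\delta^2$. If $e=g_\delta(a')$, then $ea'^2e\leq\delta^2e^2$, so $\delta^2e^2\leq eX^*Xe$. Hence $e\in A$ and $n[e]\leq4n[r_1]\leq[r]$.
\end{proof}

\head{Theorem 3.9.}\textit{If $A$ is a pure $C^*$--algebra, then $\RR(A)\leq1$.}

\begin{proof}
Let $a,b\in\wA_{\rm sa}$ and $0<\gamma<1/2$, and put $\beta=\gamma^2/3$. After adding a small scalar we may assume that $a$ is invertible modulo $A$. We will change $a$ three times, each time by an element of $A_{\rm sa}$ of norm less than $\gamma$, and then change $b$.

First apply 3.8 with $B=A$ and $n=4$. This gives $a_1$ and $\delta_1$ such that $e=g_{\delta_1}(a_1)$ is in $A$ and $4[e]\leq[r]$ for some $r\in A_+$. Let $T_1=T_{\delta_1}(a_1,b)$. Then $T_1\in A$ and $[T_1]\leq2[e]$.

Next we find $a_2$ and $\delta_2\leq\delta_1$ such that, for $T_2=T_{\delta_2}(a_2,b)$,
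\[
(2\beta-T_2)_+\ \text{ is full in }\wA. \tag{3}
\]
Let $J$ be the ideal of $\wA$ generated by $(\beta-T_1)_+$. If $J=\wA$, take $a_2=a_1$ and $\delta_2=\delta_1$. Otherwise let $\rho:\wA\to D=\wA/J$ be the quotient map. Since $\rho(T_1)\geq\beta$ and $T_1\in A$, we have $\rho(A)=D$. Thus $D$ is pure. It is also properly infinite, because
\[
2[1_D]\leq2[\rho(T_1)]\leq4[\rho(e)]\leq[\rho(r)]\leq[1_D].
\]
By 3.6, Lemma 3.3 applies to $\rho(a_1)$ and $\rho(b)$. Lift the resulting perturbation to $A_{\rm sa}$ without increasing its norm. We obtain $a_2$, as close to $a_1$ as we wish, a number $\delta_2\leq\delta_1$, and an isometry $v$ in $D$ with $\|v^*\rho(T_2)v\|<\beta$. Take $a_2$ so close that $\|T_{\delta_1}(a_2,b)-T_1\|\leq\beta$. Then
\[
T_2\leq T_{\delta_1}(a_2,b)\leq T_1+\beta .
\]
If an irreducible representation $\pi$ satisfied $\pi(T_2)\geq2\beta$, it would satisfy $\pi(T_1)\geq\beta$. It would therefore factor through $D$, and this is ruled out by the existence of $v$. So (3) holds.

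Let $h=(2\beta-T_2)_+$ and $B=\overline{hAh}$. An irreducible representation of $A$ vanishing on $B$ would extend to one of $\wA$ vanishing on $h$, so $B$ is full in $A$. Apply 3.8 to $a_2$ and $B$ with $n=1$. We obtain $a_3$, $\delta_3\leq\delta_2$, and $r'\in B_+$ with $[g_{\delta_3}(a_3)]\leq[r']$. As above, we take $a_3$ so close to $a_2$ that
\[
T_{\delta_3}(a_3,b)\leq T_{\delta_2}(a_3,b)\leq T_2+\beta .
\]
By 2.2(ii) there is a contraction $u$ in $\overline{r'A}$ with $u^*u=f(g_{\delta_3}(a_3))$, where $f(1)=1$. Since $u\in\overline{h\wA}$, we have $u^*T_2u\leq2\beta$. Hence $\|u^*T_{\delta_3}(a_3,b)u\|\leq3\beta=\gamma^2$. By Lemma 3.1 the pair $(a_3,\,b+2\gamma(u+u^*))$ is unimodular, and its entries are within $4\gamma$ of $a$ and $b$.
\end{proof}

\head{Corollary 3.10.}\textit{Every purely infinite $C^*$--algebra $A$ has real rank at most one. If $A$ is also separable, then $\RR(A)=0$ when both of the following hold, and $\RR(A)=1$ otherwise:}

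(i) \textit{The primitive ideal space of $A$ has a basis of compact open sets.}

(ii) \textit{The map $K_0(I)\to K_0(I/J)$ is surjective for all ideals $J\subset I$ of $A$.}

\begin{proof}
By [PR, Theorem 4.2], (i) and (ii) together characterize real rank zero for separable purely infinite algebras. The rest follows from 2.3 and 3.9.
\end{proof}

\head{3.11. Remarks and Questions.}
(i) The bound in both theorems is attained, for example by $C([0,1])\otimes\mathcal O_2$. Neither theorem contains the other. A finite algebra cannot have the squeezing property, and $\bB\tmin\bB$ is not pure, since it has an ideal isomorphic to $\bK$.

(ii) The arguments leave two natural cases undecided. Does every unital properly infinite $C^*$--algebra have real rank at most one? And is $\RR(M\tmin N)\leq1$ when $M$ and $N$ are factors of type II$_1$?

\section{A Question of H. Thiel.}

By Corollary 3.5, $\RR(Q\tmax Q)$ is $0$ or $1$. To exclude $0$ we use a $K$--theoretic obstruction of the kind employed in [KO] and [O]. We locate it in a corner cut out by a Kazhdan projection. The use of such projections in tensor products goes back to Wassermann [Wa].

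\head{Lemma 4.1.}\textit{Let $s$ be an isometry in a unital $C^*$--algebra $A$, let $w$ be a unitary commuting with $s$, and let $q=1-ss^*$. If $qw$ has non--zero class in $K_1(qAq)$, then $\RR(A)\neq0$.}

\begin{proof}
We have $w=(qw+1-q)(sws^*+q)$, and the second factor has the same class as $w$. So the class of $qw$ is in the kernel of $K_1(qAq)\to K_1(A)$. Let $J$ be the ideal generated by $q$. Since $qAq$ is a full corner of $J$, the map $K_1(qAq)\to K_1(J)$ is an isomorphism. If $\RR(A)=0$, then projections in matrix algebras over $A/J$ lift, by [BP1, Theorems 2.10 and 3.14]. Then $K_0(A)\to K_0(A/J)$ is surjective, so $K_1(J)\to K_1(A)$ is injective, a contradiction.
\end{proof}

\head{Theorem 4.2.}

(i) \textit{$\RR(Q\tmax Q)=1$.}

(ii) \textit{$\RR(\bB\otimes_\alpha\bB)=1$ and $\RR(\bB\otimes_\alpha Q)=1$ for all $C^*$--norms $\alpha$.}

\begin{proof}
All the upper bounds come from 3.5. Let $S$ be the unilateral shift on $\cL=\ell^2$, let $e$ be a unit vector in $\ker S^*$, and let $\varpi$ denote the quotient map onto the Calkin algebra.

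(ii) Each of these algebras maps onto $\bB\tmin Q$. There Lemma 4.1 applies with $s=S\otimes1$ and $w=1\otimes\varpi(S)$, since the corner is $Q$ and $S$ has non--zero index. (This recovers Osaka's lower bound.)

(i) The group $\Gamma=SL_3(\mathbb Z)$ has property (T), and its finite quotients provide irreducible unitary representations of arbitrarily large finite dimension. Choose such representations $\pi_n$, on spaces $\cH_n$ of dimension $d_n$, with $d_n\geq4^nd_{n-1}$ for $n\geq2$. Let
\[
\cH=\bigoplus_{n\geq1}\cH_n\otimes\cL,\qquad\pi=\bigoplus_{n\geq1}\pi_n\otimes1,\qquad S_1=\bigoplus_{n\geq1}1\otimes S .
\]
The algebra $C=B(\cH)\tmin B(\overline\cH)$ acts on $\cH\otimes\overline\cH$. We identify this space with the Hilbert--Schmidt operators on $\cH$, so that $x\otimes\overline y$ acts by $X\mapsto xXy^*$. Let $N$ be the ideal of $C$ generated by the elements $x\otimes\overline y$ with $x$ or $y$ compact. Then $C/N$ is a quotient of $Q\tmax Q$. Since real rank zero passes to quotients and corners, it is enough to find a corner of a quotient of $C/N$ to which 4.1 applies.

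Let $p$ be the projection onto the invariant vectors of $\pi\otimes\overline\pi$. By property (T), $p$ lies in the $C^*$--algebra generated by this representation, and so in $C$. By Schur's lemma its range consists of the Hilbert--Schmidt operators $\bigoplus1\otimes X_n$. The elements
\[
s=p(S_1\otimes1)\quad\text{and}\quad w=p(1\otimes\overline{S_1})
\]
are commuting isometries in $pCp$. Write $\theta_{\xi,\eta}$ for the rank one operator $\langle\,\cdot\,,\eta\rangle\xi$ on $\cL$. Define isometries $V_n:\overline\cL\to\cH\otimes\overline\cH$ and $W_n:\cL\to\cH\otimes\overline\cH$ by
\[
V_n\overline\eta=d_n^{-1/2}\,1_{\cH_n}\otimes\theta_{e,\eta},\qquad
W_n\xi=d_n^{-1/2}\,1_{\cH_n}\otimes\theta_{\xi,e}.
\]
Then, with strongly convergent sums,
\[
q:=p-ss^*=\sum_nV_nV_n^*,\qquad q':=p-ww^*=\sum_nW_nW_n^* .
\]

The image of a unit vector under $V_n$ or $W_n$ has operator norm $d_n^{-1/2}$ and trace norm $d_n^{1/2}$. Let $c=x\otimes\overline y$, where $x$ and $y$ are contractions. Then $c$ increases neither of these norms. The inequality $|\mathrm{Tr}(Y^*X)|\leq\|Y\|\,\|X\|_1$, with the trace norm on the side of the smaller index, gives
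\[
\|V_n^*cV_m\|\leq2^{-\max(m,n)}\quad\text{and}\quad\|V_n^*cW_m\|\leq2^{-\max(m,n)},\qquad m\neq n. \tag{4}
\]
Also $V_n^*cW_n$ has finite rank, since its value at $\xi$ depends only on the $d_n^2$ numbers $\langle x(\omega_j\otimes\xi),\omega_i\otimes e\rangle$, where $\{\omega_i\}$ is a basis of $\cH_n$.

Identify $Q$ with the Calkin algebra of $\overline\cL$, and define a completely positive contraction
\[
\Phi:C\to Q_\infty=\ell^\infty(Q)/c_0(Q),\qquad\Phi(c)=\big(\varpi(V_n^*cV_n)\big)_n .
\]
We claim that, for all $c_1,c_2$ in $C$,
\[
\Phi(c_1qc_2)=\Phi(c_1)\Phi(c_2),\qquad\Phi(c_1q'c_2)=0,\qquad\Phi(N)=0. \tag{5}
\]
For the first two equations we may assume that $c_1$ is an elementary tensor of contractions. Insert the series for $q$ or $q'$. By (4) the terms with $m\neq n$ have total norm at most $n2^{-n}\|c_2\|$. The remaining term is $(V_n^*c_1V_n)(V_n^*c_2V_n)$ in the first case, and it has finite rank in the second. The third equation holds because the restriction of a compact operator to $\cH_n\otimes\cL$ tends to $0$ in norm.

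Let $I$ be the ideal of $C$ generated by $N$ and $q'$, and let $A=p(C/I)p$. In $A$ the element $w$ is unitary. By (5), $\Phi$ vanishes on $I$ and induces a unital $*$--homomorphism from $qAq$ to $Q_\infty$. It takes $qw$ to the constant sequence $\varpi(\overline S)$. This has non--zero class in $K_1(Q_\infty)$. Otherwise some $\varpi(\overline S)\oplus1_k$ would be a norm limit of products of exponentials in $\bM_{k+1}(Q)$, whereas its index is $-1$. Thus $\RR(A)\neq0$ by Lemma 4.1.
\end{proof}

\end{document}
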